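# The Freiheitssatz for groups with left-orderable quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** An equation over an arbitrary group is solvable, provided that it remains a genuine equation over some left-orderable quotient of that group. Likewise, two arbitrary groups embed in their one-relator product, provided that the relator is not conjugate into a factor after both groups are replaced by suitable left-orderable quotients. No assumption is made on torsion or on exponent sums. As an application, we obtain SQ-universality for a wide class of one-relator relative presentations, including presentations with a single additional generator.

*Key words*: relative presentations, equations over groups, Freiheitssatz, left-orderable groups, SQ-universality.

*MSC*: 20F70, 20E06, 20F05, 20F60.

## 1. Introduction

Let $G$ be a group, let $F$ be the free group with basis $x_1,\dots,x_n$, and let $w\in G*F$. The equation $w=1$ is called *solvable over* $G$ if the natural homomorphism from $G$ to
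$$\widetilde G=\langle G,x_1,\dots,x_n\mid w=1\rangle=(G*F)/\langle\!\langle w\rangle\!\rangle$$
is injective. Solvability of systems of equations is defined in the same way.

Levin [Le62] conjectured that, over a torsion-free group, $w=1$ is solvable whenever $w$ is not conjugate to an element of $G$. Klyachko proved this for one unknown with exponent sum $\pm1$ [Kl93]. In [Kl06] he studied such unimodular presentations further, and he used them to show that $\widetilde G$ is SQ-universal if $G$ is nontrivial and torsion-free and $n\ge2$.

Two general solvability theorems are now available. The first restricts the equations and allows any group. A finite system is *nonsingular* if the rows of its exponent-sum matrix are linearly independent over $\mathbb Q$.

**Theorem on nonsingular systems** [OAI26, Theorem 1.1]. *Every finite nonsingular system of equations over an arbitrary group is solvable.*

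This was Howie's conjecture. It was known earlier for finite groups [GR62] and for locally indicable groups [How81].

The second theorem restricts the groups and allows any relator. Call an element of a free product $A*B$ *hyperbolic* if it is conjugate neither into $A$ nor into $B$.

**Chen–Lodha theorem** [CL25, Theorem B]. *If $A$ and $B$ are left-orderable and $w\in A*B$ is hyperbolic, then $A$ and $B$ embed in $(A*B)/\langle\!\langle w\rangle\!\rangle$.*

For locally indicable factors, this goes back to Brodskii [B84], Howie [How81] and Short [Sh81].

Neither theorem applies to an equation with zero exponent sums over a group that is not left-orderable. We show that it is enough for a *quotient* of the coefficient group to be left-orderable. The kernel may be arbitrary, and the trivial group counts as left-orderable. A bar always denotes the image under the relevant quotient map.

**Theorem 1.** *Let $G$ be an arbitrary group and let $w\in G*F$. Suppose that $G$ has a left-orderable quotient $\bar G$ such that $\bar w\in\bar G*F$ is not conjugate to an element of $\bar G$. Then the equation $w=1$ is solvable over $G$.*

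*Moreover, if $x_i$ occurs in the cyclically reduced form of $\bar w$, then $G*\langle x_j\ ;\ j\ne i\rangle$ embeds naturally in $\widetilde G$.*

The *content* of $w$ is its image in $F$. Taking $\bar G=\{1\}$ gives the following.

**Corollary 1.** *Every equation with nontrivial content is solvable over every group.*

This was conjectured by Klyachko and Thom [KlT17] and proved for hyperlinear groups by Nitsche and Thom [NT22].

Theorem 1 also applies to equations with trivial content. Consider
$$g_1t^{\varepsilon_1}g_2t^{\varepsilon_2}\cdots g_pt^{\varepsilon_p}=1,\qquad p\ge1,\quad g_i\in G,\quad \varepsilon_i=\pm1. \tag{1}$$
Call $g_i$ a *turning coefficient* if $\varepsilon_{i-1}=-\varepsilon_i$, with indices taken modulo $p$.

**Corollary 2.** *Equation (1) is solvable over $G$ if all its turning coefficients have infinite order in $G/[G,G]$. In particular, it is solvable over $\mathrm{GL}_m(K)$, where $K$ is any field, if no turning coefficient has a root of unity as its determinant.*

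**Remark 1.** The condition on $\bar w$ in Theorem 1 cannot be weakened if only $\bar G$ and $\bar w$ are known. If $\bar w$ is conjugate to $g\in\bar G$, then it lifts to an unsolvable equation over $\bar G\times\mathbb Z_2$: take a conjugate of $(g,z)$ with $z\ne1$.

**Remark 2.** We do not settle Levin's conjecture. Our results say nothing about an equation that degenerates over every left-orderable quotient of the group generated by its coefficients.

Theorem 1 is derived from the corresponding statement for one-relator products.

**Theorem 2.** *Let $A$ and $B$ be arbitrary groups and let $w\in A*B$. Suppose that there are left-orderable quotients $\bar A$ of $A$ and $\bar B$ of $B$ such that $\bar w\in\bar A*\bar B$ is hyperbolic. Then $A$ and $B$ embed naturally in $(A*B)/\langle\!\langle w\rangle\!\rangle$.*

**Corollary 3.** *Let $G_1,\dots,G_l$ be arbitrary groups with left-orderable quotients $\bar G_1,\dots,\bar G_l$, and let $w\in G_1*\dots*G_l$. If the cyclically reduced form of $\bar w$ involves $\bar G_i$ and at least one other factor, then both $G_i$ and the free product of all $G_j$ with $j\ne i$ embed in $(G_1*\dots*G_l)/\langle\!\langle w\rangle\!\rangle$.*

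A group is *SQ-universal* if each countable group is isomorphic to a subgroup of one of its quotients. The hypothesis of Theorem 1 does not involve the kernel of $G\to\bar G$, so this kernel can be altered freely. This leads to the next result.

**Theorem 3.** *Under the hypotheses of Theorem 1, suppose that $G$ is SQ-universal and $\bar G$ is not (for example, $\bar G$ is solvable). Then $\widetilde G$ is SQ-universal.*

Theorem 3 applies, for instance, when $w$ has nontrivial content and $G$ is a free product of two nontrivial groups, not both of order two. Such a $G$ is SQ-universal [LS77]. Thus the SQ-universality assertion of [Kl06, Theorem 3] needs neither torsion-freeness nor unimodularity.

The proof of Theorem 2 has two ingredients. The first is the following recent result.

**González–Mittal–Wood theorem** [GMW26, Theorem A]. *Let $A$ and $B$ be left-orderable, and let $u\in A*B$ be hyperbolic and not a proper power. Join a $K(A,1)$ to a $K(B,1)$ by an edge and attach a 2-cell along a loop representing $u$. The resulting complex is aspherical.*

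The second is a solvability criterion. Given a homomorphism $\theta\colon G*F\to Q$ to any group $Q$, define the Fox derivatives $D_i\colon G*F\to\mathbb Z[Q]$ by
$$D_i(uv)=D_i(u)+\theta(u)D_i(v),\qquad D_i(G)=\{0\},\qquad D_i(x_j)=\delta_{ij}.$$

**Theorem 4.** *Let $G$ be an arbitrary group and let $w_1,\dots,w_m\in G*F$. Suppose that a homomorphism $\theta\colon G*F\to Q$ sends every $w_j$ to $1$, and that the vectors*
$$\bigl(D_1(w_j),\dots,D_n(w_j)\bigr),\qquad j=1,\dots,m,$$
*are linearly independent in the left $\mathbb Z[Q]$-module $\mathbb Z[Q]^n$. Then the system $w_1=\dots=w_m=1$ is solvable over $G$.*

The idea of making a system nonsingular by passing to a covering is due to Krstić [Kr85] and Gersten [Ge87], and it is used systematically in [NT22]. In [NT22] the covering is taken after the coefficients have been erased, which corresponds to $\theta(G)=\{1\}$. Here $G$ is allowed to act on the covering, and this is what reaches equations with trivial content.

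The arguments below are short. Their depth lies in the three theorems quoted above, which we use without proof.

**Notation.** The symbols $\langle X\rangle$ and $\langle\!\langle X\rangle\!\rangle$ denote the subgroup generated by $X$ and the normal closure of $X$. We use two standard facts: torsion-free abelian groups are left-orderable, and free products of left-orderable groups are left-orderable [Vi49].

## 2. Proof of Theorem 1 and of the corollaries

Since $\bar w$ is not conjugate into $\bar G$, some $x_i$ occurs in its cyclically reduced form. It therefore suffices to prove the second assertion. Put
$$A=G*\langle x_j\ ;\ j\ne i\rangle,\qquad \bar A=\bar G*\langle x_j\ ;\ j\ne i\rangle,\qquad B=\bar B=\langle x_i\rangle.$$
The groups $\bar A$ and $\bar B$ are left-orderable, and $\bar w$ is not conjugate into $\bar A$.

**Case 1:** $\bar w$ *is conjugate into* $\bar B$. Then $\bar w$ is conjugate to $x_i^k$ with $k\ne0$, so the exponent sum of $x_i$ in $w$ is $k$. Thus $w=1$ is a nonsingular equation over $A$ in the unknown $x_i$. By the theorem on nonsingular systems, $A$ embeds in $\widetilde G$.

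**Case 2:** $\bar w$ *is not conjugate into* $\bar B$. Then $\bar w$ is hyperbolic, and $A$ embeds in $\widetilde G$ by Theorem 2.

This proves Theorem 1, and with it Corollary 1.

For Corollary 2, let $\bar G$ be the quotient of $G/[G,G]$ by its torsion subgroup. The turning coefficients survive in $\bar G$. Hence the image of the left-hand side of (1) is cyclically reduced and contains $t^{\pm1}$, and Theorem 1 applies.

For Corollary 3, apply Theorem 2 with $B=G_i$ and with $A$ the free product of the remaining factors.

## 3. Proof of Theorem 2

We may assume that $A$ and $B$ are finitely generated. Indeed, let $A_0\le A$ and $B_0\le B$ be generated by the letters of $w$. Their images in $\bar A$ and $\bar B$ satisfy the hypothesis. If $A_0$ and $B_0$ embed in $P_0=(A_0*B_0)/\langle\!\langle w\rangle\!\rangle$, then
$$(A*B)/\langle\!\langle w\rangle\!\rangle=A*_{A_0}P_0*_{B_0}B,$$
and this amalgam contains $A$ and $B$.

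Since $\bar w$ is hyperbolic, we can write $\bar w=u^k$, where $k\ge1$ and $u\in\bar A*\bar B$ is hyperbolic and not a proper power. Put
$$Q=(\bar A*\bar B)/\langle\!\langle u\rangle\!\rangle,$$
and let $\pi\colon\bar A*\bar B\to Q$ be the natural map. Define $\Delta\colon\bar A*\bar B\to\mathbb Z[Q]$ by
$$\Delta(vv')=\Delta(v)+\pi(v)\Delta(v'),\qquad \Delta(a)=0,\qquad \Delta(b)=\pi(b)-1\qquad(a\in\bar A,\ b\in\bar B).$$
Such a map exists and is unique, because derivations on the factors of a free product extend uniquely to the product.

**Lemma 1.** *If $\lambda\in\mathbb Z[Q]$ and $\lambda\,\Delta(\bar w)=0$, then $\lambda=0$.*

*Proof.* Let $L$ be the complex obtained from a $K(\bar A,1)$, a $K(\bar B,1)$, an edge $e$ directed from the first to the second, and a 2-cell attached along $u$. We place the base point at the initial vertex of $e$. Then $\pi_1L=Q$, and the universal cover $\widetilde L$ is contractible by the González–Mittal–Wood theorem.

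Let $Z\subseteq\widetilde L$ be the preimage of $K(\bar A,1)\sqcup K(\bar B,1)$. By the Chen–Lodha theorem, $\bar A$ and $\bar B$ embed in $Q$, so every component of $Z$ is simply connected. The exact sequence
$$0=H_2(\widetilde L)\to H_2(\widetilde L,Z)\to H_1(Z)=0$$
shows that $H_2(\widetilde L,Z)=0$.

Outside $Z$, the complex $\widetilde L$ has one free $Q$-orbit of edges, one free $Q$-orbit of 2-cells, and no other cells. So the relative chain complex consists of a single map $\partial\colon\mathbb Z[Q]\to\mathbb Z[Q]$, and this map is injective.

To compute $\partial$, let $\tilde e$ be the lift of $e$ at the base point of $\widetilde L$. A letter $a\in\bar A$ is represented by a loop that avoids $e$. A letter $b\in\bar B$ is represented by a loop that crosses $e$, runs in $K(\bar B,1)$ and returns along $e$. The lift of this loop gives the relative chain
$$\tilde e-\pi(b)\tilde e=-\Delta(b)\tilde e.$$
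By induction on length, the lift of any $v\in\bar A*\bar B$ gives $-\Delta(v)\tilde e$. Thus $\partial(\lambda)=-\lambda\Delta(u)$.

Finally, $\pi(u)=1$ implies $\Delta(\bar w)=k\Delta(u)$. Since $\mathbb Z[Q]$ has no additive torsion, the lemma follows. ∎

Now put $G=A*B$, and consider the homomorphism
$$\iota\colon A*B\to G*\langle t\rangle,\qquad a\mapsto a,\quad b\mapsto t^{-1}bt.$$
Define $\theta\colon G*\langle t\rangle\to Q$ by $\theta(g)=\pi(\bar g)$ for $g\in G$ and $\theta(t)=1$. Let $D$ be the corresponding Fox derivative with respect to $t$.

For $a\in A$ and $b\in B$ we have $D(\iota(a))=0$ and $D(\iota(b))=\pi(\bar b)-1$. Hence
$$\theta(\iota(v))=\pi(\bar v)\quad\text{and}\quad D(\iota(v))=\Delta(\bar v)\qquad\text{for all }v\in A*B.$$
In particular, $\theta(\iota(w))=1$. By Lemma 1, the equation $\iota(w)=1$ satisfies the hypothesis of Theorem 4. So $G$ embeds in $R=\langle G,t\mid\iota(w)=1\rangle$.

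The map $\iota$ induces a homomorphism $(A*B)/\langle\!\langle w\rangle\!\rangle\to R$. On $A$ it is the inclusion, and on $B$ it is the inclusion followed by conjugation by $t$. Both of these maps are injective, which proves Theorem 2.

## 4. Proof of Theorem 3

Let $S$ be a countable group. Since $\bar G$ is not SQ-universal, there is a countable group $U$ that embeds in no quotient of $\bar G$. Embed $S\times U$ in a countable simple group $T$ (see [LS77]). Since $G$ is SQ-universal, we may choose a normal subgroup $M$ of $G$ with $T\le G/M$.

Let $K$ be the kernel of $G\to\bar G$. The intersection $T\cap KM/M$ is normal in $T$. If it were trivial, then $T$, and hence $U$, would embed in $G/KM$, which is a quotient of $\bar G$. So the intersection is all of $T$, that is,
$$T\le KM/M\cong K/(K\cap M).$$

Thus $S$ embeds in $G_0=G/(K\cap M)$. The group $G_0$ still maps onto $\bar G$, and the image $w_0\in G_0*F$ of $w$ still maps to $\bar w$. By Theorem 1, $G_0$ embeds in $(G_0*F)/\langle\!\langle w_0\rangle\!\rangle$. This group is a quotient of $\widetilde G$ and contains $S$, as required.

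## 5. Proof of Theorem 4

Put $N=G\cap\ker\theta$. We construct a nonsingular system over $N$ and use a solution of it to build an action of $G*F$.

Choose a representative in each left coset of $\theta(G)$ in $Q$, taking $1$ for the coset $\theta(G)$ itself. For each $q\in Q$, choose $\sigma(q)\in G$ such that $q\,\theta(\sigma(q))^{-1}$ is the representative of $q\,\theta(G)$, taking $\sigma(1)=1$. Put
$$c(q,g)=\sigma(q)\,g\,\sigma\bigl(q\theta(g)\bigr)^{-1}\qquad(q\in Q,\ g\in G).$$
The elements $q$ and $q\theta(g)$ lie in the same coset, so $c(q,g)\in N$. Moreover,
$$c(q,gh)=c(q,g)\,c(q\theta(g),h)\qquad(g,h\in G).$$

Let $E$ be the free product of $N$ and the free group with basis $\{y_{i,q}\ ;\ 1\le i\le n,\ q\in Q\}$. The formulae
$$(f,q)\cdot g=\bigl(f\,c(q,g),\ q\theta(g)\bigr),\qquad (f,q)\cdot x_i=\bigl(f\,y_{i,q},\ q\theta(x_i)\bigr)$$
define a right action of $G$ on the set $E\times Q$, together with $n$ permutations of this set. Hence they define a right action of $G*F$. Each $v\in G*F$ acts by a formula
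$$(f,q)\cdot v=\bigl(f\,c(q,v),\ q\theta(v)\bigr), \tag{2}$$
where $c(q,v)\in E$ does not depend on $f$, and
$$c(q,vv')=c(q,v)\,c(q\theta(v),v'). \tag{3}$$

**Lemma 2.** *The exponent sum of $y_{i,p}$ in $c(q,v)$ equals the coefficient of $p$ in $q\,D_i(v)$.*

*Proof.* For $v\in G$ both numbers are zero. For $v=x_j$ we have $c(q,v)=y_{j,q}$ and $qD_i(v)=\delta_{ij}q$. For $v=x_j^{-1}$ we have
$$c(q,v)=y_{j,\,q\theta(x_j)^{-1}}^{-1}\qquad\text{and}\qquad qD_i(v)=-\delta_{ij}\,q\theta(x_j)^{-1}.$$
The general case follows by induction on length, using (3) and the identity $qD_i(vv')=qD_i(v)+q\theta(v)D_i(v')$. ∎

Consider the following system over $N$ in the unknowns $y_{i,q}$:
$$c(q,w_j)=1,\qquad q\in Q,\quad j=1,\dots,m. \tag{4}$$
Suppose that a finite integral combination of its exponent-sum rows, with coefficients $\lambda_{q,j}$, vanishes. By Lemma 2,
$$\sum_{j=1}^m\Bigl(\sum_q\lambda_{q,j}\,q\Bigr)D_i(w_j)=0\qquad\text{for }i=1,\dots,n.$$
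The hypothesis of Theorem 4 then forces all $\lambda_{q,j}$ to be zero. So every finite subsystem of (4) is nonsingular, and hence solvable over $N$ by the theorem on nonsingular systems.

Any consequence of (4) is a consequence of finitely many of its equations. Therefore $N$ embeds in
$$\widehat E=E\big/\langle\!\langle\, c(q,w_j)\ ;\ q\in Q,\ j=1,\dots,m\,\rangle\!\rangle.$$

Formula (2) also defines an action of $G*F$ on $\widehat E\times Q$. Each $w_j$ acts trivially, because $\theta(w_j)=1$ and $c(q,w_j)=1$ in $\widehat E$. So the action factors through $(G*F)/\langle\!\langle w_1,\dots,w_m\rangle\!\rangle$.

It remains to check that every $g\in G\setminus\{1\}$ moves the point $(1,1)$. If $\theta(g)\ne1$, then $g$ changes the second coordinate. If $\theta(g)=1$, then $g\in N$ and $(1,1)\cdot g=(g,1)$, where $g\ne1$ in $\widehat E$. Thus $G$ embeds in the quotient, and Theorem 4 is proved.
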